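\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title[Lower bounds on coarsening]{Lower bounds on coarsening for nonlocal and classical Cahn--Hilliard equations with weak noise}
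\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlocal and the classical Cahn--Hilliard equation on a large torus of any dimension $d$, with constant mobility, a regular potential of quadratic growth and a conservative noise of small amplitude $\sigma$. We prove that coarsening takes place, at a rate independent of the volume and of $\sigma$, for $|\log\sigma|^{2d+18}\le t\le1/\sigma$. For every initial datum of bounded energy density and at most times, the expected squared curvature of the interfaces per unit volume is $O(t^{-\beta})$ and their expected area per unit volume is $O(1/\log t)$. If the kernel has an algebraic tail, the area also decays algebraically. Mixtures in the spinodal interval separate into the two pure phases, with corresponding rates for the free energy. The logarithmic rate is optimal for the classical equation in one dimension. These bounds go in the direction opposite to those of Kohn and Otto. The main step is to show that the escape from an unstable pattern releases an amount of energy proportional to the volume.
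\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A binary mixture quenched below its critical temperature splits into domains of two phases, and these domains then grow. The standard description of this process is the Cahn--Hilliard equation
\begin{equation}\label{ch}
\partial_t\varphi=\Delta\mu,\qquad \mu=K\varphi+F'(\varphi),
\end{equation}
where $\varphi$ is the order parameter and $F$ is a double-well potential. In the \emph{classical} model \cite{CH} one has $K=-\Delta$. In the \emph{nonlocal} model, which goes back to the derivation from lattice gases in \cite{GL},
\[
K\varphi=a\varphi-J*\varphi,\qquad a=\int_{\R^d}J\,dx .
\]
Both are gradient flows in $H^{-1}$ of the free energy
\[
\cE(\varphi)=\int_\Omega\Big(\frac12\varphi K\varphi+F(\varphi)\Big)dx .
\]

Much is known about the longtime behavior in a fixed bounded domain (see \cite{Wu} for the classical case). For the nonlocal equation, Gal and Grasselli \cite{GG} constructed exponential attractors and proved that each solution tends to a single equilibrium when $F$ is analytic. The separation property needed to treat singular potentials without viscosity was established later in \cite{GGG,Po}. The constants in these results depend on the domain, and the limiting equilibrium is not identified. In particular, the results do not say whether the mixture ever separates into large domains.

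The physical predictions concern precisely this point, in a system much larger than the interaction range. For short-range forces the domain size is expected to grow like $t^{1/3}$ if $d\ge2$, and like $\log t$ if $d=1$. Kernels with algebraic tails should give power laws in every dimension (see \cite{Br,La}). Kohn and Otto \cite{KO} proved, in a time-averaged sense and uniformly in the volume, that coarsening is never faster than $t^{1/3}$. Their method has been extended to many models, nonlocal ones included \cite{CNO,Sl}. A bound in the opposite direction cannot hold for all solutions of \eqref{ch}, since there are unstable periodic equilibria. It requires some form of genericity. The known results of this kind concern the first stage of the decomposition \cite{BMW}, reduced models \cite{GM,NP}, or nonconserved dynamics \cite{DOPT,HLR}. To our knowledge, no lower bound on the coarsening rate which is uniform in the volume has been proved for a Cahn--Hilliard equation, either with random data or with weak noise.

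In this paper we prove such bounds when the genericity is provided by a weak conservative noise, as proposed by Cook \cite{Co}. We consider
\begin{align}
&d\varphi=\Delta\mu\,dt+\sigma\,dW,\quad \mu=K\varphi+F'(\varphi),&&\text{in }\Omega\times(0,\infty),\label{eq}\\
&\varphi(0)=\varphi_0,&&\text{in }\Omega=(\R/L\mathbb Z)^d,\label{ic}
\end{align}
where $\partial_tW$ is the divergence of a spatially mollified white noise. Our estimates hold at time scales $\tau$ such that
\begin{equation}\label{window}
|\log\sigma|^{2d+18}\le\tau\le\min\{\sigma^{-1},L\},
\end{equation}
with constants independent of $L$ and $\sigma$. Thus the volume can be sent to infinity first, and the noise can be smaller than any power of $1/\tau$. For all data of bounded energy density, the interfaces flatten at an algebraic rate and their area per unit volume is $O(1/\log\tau)$ (Theorem \ref{main1}). If, for instance, $\varphi_0$ is a constant in the spinodal interval, then (Theorem \ref{main2})
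\[
\frac{\E\,\cE(\varphi(\tau))}{|\Omega|}\le
\begin{cases}
C/\log\tau&\text{for $K=-\Delta$ or a short-range kernel},\\
C\tau^{-\beta}&\text{for a kernel with an algebraic tail}.
\end{cases}
\]
The exponent $\beta>0$ is far from the conjectured ones, and we do not settle the case of $\sigma=0$ with random initial data.

The proof has a static and a dynamic part. First we show that a nearly stationary pattern with too much interface has a positive density of unstable directions. The test functions come from the theory of stable phase boundaries \cite{SZ,CSV}, and we count directions by Kr\"oger's averaging argument \cite{Kr}. Then we show that the solution leaves such a pattern. The general scheme, which is to compare two trapped trajectories and to bound displacement by dissipation, is that of the saddle escape theorems in nonconvex optimization \cite{Jin}. Those theorems give an energy drop of order one, which is negligible here. To obtain a drop of order $|\Omega|$, we must exclude that a sparse set of fully nonlinear defects stabilizes the rest of the system. We record finitely many cell averages on the defects, in the spirit of \cite{JT}. A Carleman estimate of Lions--Malgrange type \cite{LM} shows that, on trapped trajectories, these few numbers nearly determine a Gaussian vector of much higher dimension. Trapping is therefore unlikely.

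The plan is the following. Section 2 treats arbitrary initial data and contains the two arguments just described. Section 3 deals with mixtures in the spinodal interval. In Section 4 we discuss the optimality of the estimates.

\section{Arbitrary initial data}

\subsection{Assumptions and basic estimates}

Let $d\ge1$, $L\ge2$ and $N:=|\Omega|=L^d$. Functions on $\Omega$ are identified with periodic functions, and convolutions are taken over $\R^d$. We write $\langle v\rangle$ for the mean of $v$, and $\|\cdot\|$, $(\cdot,\cdot)$ for the norm and the inner product of $L^2(\Omega)$. The space $\cH$ consists of the elements of $H^{-1}(\Omega)$ with zero mean. Its norm is $\|v\|_*=\|(-\Delta)^{-1/2}v\|$ and its inner product is $(\cdot,\cdot)_*$. We set $\cV=L^2(\Omega)$ in the nonlocal case and $\cV=H^1(\Omega)$ in the classical case.

The following assumptions are in force throughout. The first two concern only the nonlocal case. In the classical case we put $\gamma=1$.
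\begin{enumerate}
\item[(H1)] $J\in W^{1,1}(\R^d)$ is even and nonnegative. For some $\gamma\in(0,1]$, the function $\widetilde J:=J+|x||\nabla J|$ satisfies $\int|x|^\gamma\widetilde J\,dx<\infty$.
\item[(H2)] $a+F''\ge c_0>0$ on $\R$.
\item[(H3)] $F\in C^2(\R)$, $F''$ is bounded and Lipschitz, and $f(r):=\kappa_0r-F'(r)$ is bounded for some $\kappa_0>0$.
\item[(H4)] $F\ge0$, $F(\pm1)=0$, and there are $-1<r_-<r_+<1$ such that $F''<0$ in $(r_-,r_+)$ and $F''>0$ outside $[r_-,r_+]$.
\item[(H5)] $W=\cR B$, where $B$ is a cylindrical Wiener process on $\cH$ and $\cR v=\rho*v$. Here $\rho$ is a real even Schwartz function whose Fourier transform does not vanish.
\end{enumerate}
We say that $J$ \emph{has an algebraic tail} if $J(x)\ge c(1+|x|)^{-p}$ for some $c,p>0$.

\begin{remark}
Condition (H2) is the parabolicity assumption of \cite{GG}. Conditions (H3)--(H4) hold for $(r^2-1)^2$, continued outside an arbitrarily large interval $[-R,R]$ by its second order Taylor polynomials. Nonnegative even kernels in $W^{1,1}$ with compact support, Gaussians and Bessel kernels satisfy (H1) with $\gamma=1$. Multiples of $(1+|x|^2)^{-p/2}$, $p>d$, satisfy (H1) and have an algebraic tail. The process $W$ has the law of $\dv(\rho*\mathbf B)$, with $\mathbf B$ cylindrical on $L^2(\Omega)^d$.
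\end{remark}

We always assume that
\begin{equation}\label{data}
\varphi_0\in\cV,\qquad \cE(\varphi_0)\le E_0N .
\end{equation}
Positive constants $c,C,\beta,\sigma_0$ may change from line to line. They depend only on $d,J,F,\rho,E_0$ and, in Section 3, on the mean $m$. \emph{They never depend on $L$, $\sigma$ or $\tau$.}

Put $\kappa=\sup|F''|$. The second variation of $\cE$ at $u$ is
\[
q_u(v)=(Kv,v)+\int_\Omega F''(u)|v|^2dx,\qquad v\in\cV .
\]
For $\langle v\rangle=0$ we have $(J*v,v)\le\|\nabla J\|_{L^1}\|v\|\|v\|_*$ and $\|v\|^2\le\|\nabla v\|\|v\|_*$. Hence, in both models, there are $c_1,\kappa_1>0$ such that
\begin{equation}\label{garding}
(Kv,v)+(\inf F'')\|v\|^2\ge c_1\|v\|_\cV^2-\kappa_1\|v\|_*^2,\qquad v\in\cV\cap\cH .
\end{equation}
It follows that $q_u$ defines a self-adjoint operator $\cL_u=-\Delta(K+F''(u))$ in $\cH$. It has compact resolvent, and $\cL_u\ge-\kappa_1$.

For $u\in\cV$ and $\mu=Ku+F'(u)$, we define the densities of dissipation, of instability and of interfacial area by
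\[
\cD(u)=\frac{\|\nabla\mu\|^2}N,\qquad
\cI(u)=\sup_{v\in\cV,\ \|v\|_\infty\le1}\frac{-q_u(v)}N,\qquad
\cP(u)=\langle|\nabla u|\rangle .
\]
Note that $0\le\cI\le\kappa$. If $\cD(u)<\infty$, then $u\in H^1$ in the nonlocal case, by (H2), and $u\in H^3$ in the classical case. We can then define the density of squared curvature
\[
\cC(u)=\frac1N\Big[\sum_{i=1}^d(K\partial_iu,\partial_iu)-(K|\nabla u|,|\nabla u|)\Big].
\]
To explain the name, let $\mathbf n=\nabla u/|\nabla u|$. In the nonlocal case,
\[
N\cC(u)=\frac12\int_\Omega\int_{\R^d}J(x-y)|\mathbf n(x)-\mathbf n(y)|^2|\nabla u(x)||\nabla u(y)|\,dy\,dx .
\]
In the classical case, if $\mathrm{II}$ is the second fundamental form of the level sets (see \cite{SZ}),
\begin{equation}\label{SZ}
N\cC(u)=\int_\Omega\big(|\nabla^2u|^2-|\nabla|\nabla u||^2\big)dx\ge\int_{\{\nabla u\ne0\}}|\mathrm{II}|^2|\nabla u|^2dx .
\end{equation}

By (H3) and \eqref{garding}, the equation for $\varphi-\sigma W$ is governed by a Lipschitz operator which becomes strongly monotone after adding $\kappa_1I$. Thus, for every continuous path $W$ with smooth values of zero mean, problem \eqref{eq}--\eqref{ic} has a unique solution with
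\[
\varphi-\langle\varphi_0\rangle\in C([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);\cV).
\]
It is the limit of its Fourier--Galerkin approximations, and it is a Markov process (see \cite[Chapter 4]{LR}). We set
\[
e(t)=\E\,\cE(\varphi(t))/N,\qquad D(t)=\E\,\cD(\varphi(t)).
\]

\begin{lemma}\label{basic}
For $0\le t_1\le t_2$,
\begin{gather}
e(t_2)+\int_{t_1}^{t_2}D\,dt\le e(t_1)+C\sigma^2(t_2-t_1),\label{energy}\\
\Big(\frac1N\E\|\varphi(t_2)-\varphi(t_1)\|_*^2\Big)^{1/2}\le\int_{t_1}^{t_2}\sqrt D\,dt+C\sigma\sqrt{t_2-t_1}.\label{displ}
\end{gather}
\end{lemma}

\begin{proof}
By the Markov property it suffices to prove \eqref{energy} for $t_1=0$ and any datum in $\cV$. Apply It\^o's formula to $\cE$ along the Galerkin approximations. The It\^o correction is at most
\[
C\sigma^2\sum_{\theta\in(2\pi/L)\mathbb Z^d}(1+|\theta|^2)|\theta|^2|\widehat\rho(\theta)|^2\le C\sigma^2N .
\]
The energy is the sum of a convex functional and a weakly continuous one on $\cV$. Hence \eqref{energy} follows by lower semicontinuity. Estimate \eqref{displ} follows from \eqref{eq}, since $\|\Delta\mu\|_*=\|\nabla\mu\|$ and $\E\|W(t)\|_*^2\le CtN$.
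\end{proof}

\subsection{Decay of area and curvature}

Our first theorem requires nothing of $\varphi_0$ beyond \eqref{data}.

\begin{theorem}\label{main1}
There exist $\beta,\sigma_0,C>0$ with the following property. Let $0<\sigma\le\sigma_0$ and let $\tau$ satisfy \eqref{window}. Then there is a set $\mathcal B\subset(0,\tau)$ of measure at most $\sqrt\tau$ such that, for all $t\in(0,\tau)\setminus\mathcal B$:

(i) Near stability: $\E\,\cI(\varphi(t))+\sqrt{D(t)}\le C\tau^{-\beta}$.

(ii) Decay of curvature: $\E\,\cC(\varphi(t))\le C\tau^{-\beta}$.

(iii) Decay of area: $\E\,\cP(\varphi(t))\le C/\log\tau$. If $J$ has an algebraic tail, then $\E\,\cP(\varphi(t))\le C\tau^{-\beta}$.
\end{theorem}

In particular, droplets disappear at an algebraic rate.

\begin{corollary}
Let $d=2$ and $K=-\Delta$. Denote by $n(r,t)$ the number of contractible closed curves in the level set $\{\varphi(t)=r\}$. Then, for $t\in(0,\tau)\setminus\mathcal B$,
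\[
\frac1N\,\E\int_\R n(r,t)\,dr\le C\tau^{-\beta/2}.
\]
\end{corollary}

\begin{proof}
By parabolic regularity $\varphi(t)\in C^2$, so almost every $r$ is a regular value. A closed plane curve has total absolute curvature at least $2\pi$. The coarea formula and \eqref{SZ} then give $2\pi\int n\,dr\le\int|\mathrm{II}||\nabla\varphi|\,dx\le N\sqrt{\cC}$.
\end{proof}

The proof of Theorem \ref{main1} occupies the rest of the section.

\subsection{Instability of patterns}

The lemmas of this subsection are deterministic. In the first two, $u\in\cV$ satisfies $\cD(u)<\infty$, and we omit the argument $u$ from $\cD,\cI,\cP,\cC$ and $q$.

The operator $e^{-sK}$ is the convolution with an even probability measure $p_s$. This is the heat kernel in the classical case, and $e^{-as}\sum_{j\ge0}s^jJ^{*j}/j!$ in the nonlocal case. Consequently $(K+\kappa_0)^{-1}$ is the convolution with a positive measure of mass $1/\kappa_0$. We split
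\begin{equation}\label{split}
u=U+S,\qquad U=(K+\kappa_0)^{-1}f(u),\qquad S=(K+\kappa_0)^{-1}\mu .
\end{equation}

\begin{lemma}\label{lsplit}
There is a constant $M$ such that
\[
\|U\|_\infty\le M,\qquad \|\nabla S\|+\|(|\nabla u|-M)_+\|\le C\sqrt{N\cD}.
\]
In the classical case, also $\|\nabla U\|_\infty\le M$.
\end{lemma}

\begin{proof}
The bounds on $U$ and $\nabla S$ are immediate. In the classical case, the kernel of $\nabla(\kappa_0-\Delta)^{-1}$ is integrable, which bounds $\nabla U$. In the nonlocal case we use (H2) and
\[
(a+F''(u))\nabla u=\nabla J*U+J*\nabla S+\nabla\mu . \qedhere
\]
\end{proof}

Curvature and area force either dissipation or instability.

\begin{lemma}\label{lgeom}
We have
\begin{equation}\label{curv}
\cC\le C(\cI+\sqrt\cD+\cD)
\end{equation}
and, for every $r\ge1$,
\begin{equation}\label{area}
\cP\le\frac Cr+C\sqrt\cD+\Gamma(r)(\cI+\sqrt\cD)^{1/2}.
\end{equation}
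Here $\Gamma(r)=Ce^{Cr}$ in general, and $\Gamma(r)=Cr^C$ if $J$ has an algebraic tail.
\end{lemma}

\begin{proof}
Let $A=K+F''(u)$, acting in $L^2(\Omega)$. Differentiating the definition of $\mu$ gives $A\partial_iu=\partial_i\mu$. Hence $g=|\nabla u|$ satisfies $q(g)=(\nabla u,\nabla\mu)-N\cC$. Put $v=\min\{g,M\}$. Truncation does not increase the form of $K$, so Lemma \ref{lsplit} yields
\[
-M^2N\cI\le q(v)\le q(g)+\kappa\int_\Omega(g^2-v^2)\,dx\le-N\cC+CN(\sqrt\cD+\cD).
\]
This is \eqref{curv}.

Next let $\cT_s=e^{-sA}$. By Trotter's formula, $e^{-\kappa s}p_s*v\le\cT_sv\le e^{\kappa s}p_s*v$ for $v\ge0$. For bounded $v$ we therefore have
\begin{equation}\label{semi}
(\cT_sv,v)-\|v\|^2=-\int_0^sq(\cT_{s'/2}v)\,ds'\le se^{\kappa s}\|v\|_\infty^2N\cI .
\end{equation}
Fix $i$ and let $\psi$ be the truncation of $\partial_iu$ at the levels $\pm M$. Then
\[
\|\psi-\partial_iu\|\le C\sqrt{N\cD},\qquad \|\cT_s\partial_iu-\partial_iu\|\le se^{\kappa s}\|\partial_i\mu\|,
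\]
so that $(\cT_s\psi,\psi)\ge\|\psi\|^2-Ce^{Cs}N\sqrt\cD$. Moreover,
\[
(\cT_s|\psi|,|\psi|)=(\cT_s\psi,\psi)+4(\cT_s\psi_+,\psi_-).
\]
Using \eqref{semi} with $v=|\psi|$, we find
\begin{equation}\label{cross}
(p_s*\psi_+,\psi_-)\le Ce^{Cs}N(\cI+\sqrt\cD).
\end{equation}

There is $s\le Cr$ such that $p_s\ge e^{-Cr}dx$ on the ball $B_r$. For the heat kernel take $s=r$. In the nonlocal case $J\ne0$ by (H2) and (H4), so $J*J\ge c$ near the origin. Iterating gives $J^{*2j}\ge c^j$ on $B_{cj}$, and we take $s=2j$ with $j=\lceil r/c\rceil$. If $J$ has an algebraic tail we take instead $s=1$, since $p_1\ge e^{-a}J\ge cr^{-p}$ on $B_r$.

Let $\chi_r$ be a standard even mollifier supported in $B_{r/2}$, and put $\alpha_\pm=\chi_r*\psi_\pm$. Since $\chi_r*\chi_r\le C\mathbf 1_{B_r}$, estimate \eqref{cross} gives $\langle\alpha_+\alpha_-\rangle\le\Gamma(r)^2(\cI+\sqrt\cD)$. On the other hand,
\[
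\langle|\alpha_+-\alpha_-|\rangle\le\langle|\partial_i\chi_r*U|\rangle+C\sqrt\cD\le C/r+C\sqrt\cD .
\]
Finally, $\langle|\psi|\rangle=\langle\alpha_++\alpha_-\rangle$ and $\alpha_++\alpha_-\le|\alpha_+-\alpha_-|+2\sqrt{\alpha_+\alpha_-}$. Summing over $i$ proves \eqref{area}.
\end{proof}

We call $u$ \emph{$\lambda$-unstable} if $\cL_u$ has at least $\lambda N$ eigenvalues in $(-\infty,-\lambda]$, counted with multiplicity. One bounded test function is enough to produce this many unstable directions.

\begin{lemma}\label{ldens}
Let $n=3+2d/\gamma$. There is $c_2\in(0,1)$ such that the following holds. If $u\in\cV$, $0<\varepsilon\le1$, $\cI(u)>\varepsilon$, and $\lambda:=c_2\varepsilon^n$ satisfies $\lambda N\ge1$, then $u$ is $\lambda$-unstable.
\end{lemma}

\begin{proof}
Choose a real $v$ with $\|v\|_\infty\le1$ and $q(v)\le-\varepsilon N$. For $\theta\in(2\pi/L)\mathbb Z^d$ put $v_\theta=e^{i\theta\cdot x}v$. A direct computation gives $q(v_\theta)\le q(v)+\widehat K(\theta)N$, where the symbol $\widehat K(\theta)$ equals $|\theta|^2$ or $\int J(x)(1-\cos\theta\cdot x)\,dx$. Since $\widehat K(\theta)\le C|\theta|^\gamma$ for $|\theta|\le1$, we have $q(v_\theta)\le-\varepsilon N/2$ for at least $c\varepsilon^{d/\gamma}N$ values of $\theta$.

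Let $\Pi$ be the spectral projection of $K+F''(u)$ in $L^2(\Omega)$ for the interval $(-\infty,-\varepsilon/4]$. Then $q(v_\theta)\ge-\kappa\|\Pi v_\theta\|^2-\varepsilon N/4$. Hence $\|\Pi v_\theta\|^2\ge\varepsilon N/(4\kappa)$ for the above values of $\theta$. If $(\phi_j)$ is an orthonormal basis of $\Ran\Pi$, Parseval's identity gives
\[
\sum_\theta\|\Pi v_\theta\|^2=N\sum_j\|v\phi_j\|^2\le N\operatorname{rank}\Pi .
\]
Thus $\operatorname{rank}\Pi\ge3\varrho N$ with $\varrho=c\varepsilon^{1+d/\gamma}\le1$. For small $c_2$ we have $\varrho N\ge\lambda N\ge1$.

With $\delta=c\varrho^{1/d}$, the number of frequencies with $|\theta|\le\delta$ is at most $1+C\delta^dN\le2\varrho N$. So $\Ran\Pi$ has a subspace of dimension at least $\varrho N$ whose elements contain none of these frequencies. On it,
\[
q(\phi)\le-\frac\varepsilon4\|\phi\|^2\le-\frac{\varepsilon\delta^2}4\|\phi\|_*^2\le-\lambda\|\phi\|_*^2 .
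\]
The min-max principle concludes the proof.
\end{proof}

\subsection{Escape from unstable patterns}

The next lemma is the main step. Its point is the factor $N$ in \eqref{trap}.

\begin{lemma}\label{lescape}
There exist $c_3,\sigma_0>0$ with the following property. Let $0<\sigma\le\sigma_0$ and $\sqrt\sigma\le\lambda\le1$, and set
\[
T=8|\log\sigma|/\lambda,\qquad \eta=c_3\lambda(\lambda/T)^{(d+3)/2}.
\]
Let $u\in\cV$ be $\lambda$-unstable, let $\varphi$ solve \eqref{eq} with $\varphi(0)=u$, and put $w=\varphi-u$. Then the event
\begin{equation}\label{trap}
\int_0^T\|w\|^2dt+\|w(T)\|_*^2\le\eta N
\end{equation}
has probability at most $1/2$.
\end{lemma}

\begin{proof}
\emph{Step 1. Low modes.} Write $\cL=\cL_u$. Let $P$ be its spectral projection for $(-\infty,\Lambda]$, where $\Lambda\ge2\kappa_1$. For $z\in\cV\cap\cH$ we have $\Lambda\|z-Pz\|_*^2\le q_u(z)+\kappa_1\|z\|_*^2$, and therefore $\|z\|_*^2\le2\|Pz\|_*^2+C\Lambda^{-1}\|z\|_\cV^2$. We fix the constant $\Lambda$ so large that
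\begin{equation}\label{low}
(2\kappa_1+1)\|z\|_*^2\le C\|Pz\|_*^2+c_1\|z\|_\cV^2 .
\end{equation}
Put $b=a+F''(u)$ in the nonlocal case and $b=1$ in the classical case, so that $c\le b\le C$. We claim that
\begin{equation}\label{reg}
\|\cL\phi\|_*+\|\phi\|+\|b\phi\|_{H^1}\le C\|\phi\|_*,\qquad\phi\in\Ran P .
\end{equation}
Indeed, the spectral theorem and \eqref{garding} bound $\|\cL\phi\|_*$ and $\|\phi\|_\cV$. In the nonlocal case it remains to observe that $\|\nabla(b\phi-J*\phi)\|=\|\cL\phi\|_*$.

By \eqref{reg}, at least half of $\|\phi\|_*^2$ is carried by frequencies in a fixed ball. Hence (H5) gives $\|\cR\phi\|_*\ge c\|\phi\|_*$ on $\Ran P$. The operator $G=\cR(P\cR^2P)^{-1}:\Ran P\to\cH$ then satisfies $P\cR G=I$ and $\|G\|\le C$.

Let $\cU\subset\Ran P$ be the spectral subspace for $(-\infty,-\lambda]$, and let $k=\dim\cU\ge\lambda N$. Write the orthogonal projection of $B(1)$ onto $G\cU$ as $G\xi$, with $\xi\in\cU$. This projection is a standard Gaussian vector in $G\cU$, and it is independent of the process $B(t)-\min\{t,1\}G\xi$. We condition on that process. The solution becomes a function of $\xi$ alone, and we call $\xi$ \emph{trapped} if \eqref{trap} holds.

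\emph{Step 2. Classes of trapped vectors.} Let $h=c_4\sqrt{\lambda/T}$, where $c_4\in(0,1)$ will be fixed in Step 3. Partition $(0,T)$ into equal intervals and $\Omega$ into equal cubes, all with sides between $h/2$ and $h$. Their products $Q$ are called cells. A cell is \emph{bad} for $\xi$ if $\int_Qw^2>h^2|Q|$. Set $\vartheta=1/(4d+24)$. If $c_3$ is small in terms of $c_4$, a trapped vector has at most $\vartheta\lambda N$ bad cells. For each of them we record the number
\[
o_Q=|Q|^{-1/2}\int_Q\frac{\mathcal N}b\,dx\,dt,\qquad \mathcal N=F'(u+w)-F'(u)-F''(u)w .
\]
Since $|\mathcal N|\le2\kappa|w|$, the vector $o=(o_Q)$ has Euclidean norm at most $C\sqrt N$. For each possible set of bad cells, we partition the ball of this radius into at most $(C\sigma^{-2})^{\vartheta\lambda N}$ pieces of diameter at most $\sigma^2\sqrt N$. Two trapped vectors are in the same \emph{class} if they have the same bad cells and their vectors $o$ lie in the same piece.

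For small $\sigma$, the numbers $T$, $1/h$ and $1/\lambda$ are at most $1/\sigma$. Hence there are at most $C\sigma^{-d-3}\lambda N$ cells. Recall that $\sum_{j\le x}\binom lj\le(el/x)^x$ for $0<x\le l$. It follows that, for small $\sigma$, the number of classes is at most
\begin{equation}\label{classes}
(C\sigma^{-d-5})^{\vartheta\lambda N}\le\sigma^{-k/4}.
\end{equation}

\emph{Step 3. Each class is small.} Let $\xi_1,\xi_2$ belong to the same class. Put $\zeta=\xi_1-\xi_2$ and $z=\varphi_1-\varphi_2$. Then $z(0)=0$ and
\[
\partial_tz=\Delta\big(Kz+F'(\varphi_1)-F'(\varphi_2)\big)+\sigma\mathbf 1_{(0,1)}\cR G\zeta .
\]
Let $p=Pz$. Testing with $z$ in $\cH$ and using \eqref{garding} and \eqref{low}, we get
\[
\frac d{dt}\|z\|_*^2+c_1\|z\|^2\le C\|p\|_*^2+C\sigma^2\mathbf 1_{(0,1)}\|\zeta\|_*^2 .
\]
The function $\Phi(t)=-\lambda t/2+\lambda t^2/(4T)$ is nonincreasing on $[0,T]$, with $\Phi(0)=0$ and $e^{2\Phi(T)}=\sigma^4$. Multiplying by $e^{2\Phi}$ and integrating, we obtain
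\begin{equation}\label{Z}
Z:=\int_0^Te^{2\Phi}\|z\|^2dt\le C\int_0^Te^{2\Phi}\|p\|_*^2dt+C\sigma^2\|\zeta\|_*^2 .
\end{equation}

The low modes satisfy $p'+\cL p=g+\sigma\mathbf 1_{(0,1)}\zeta$, where $g(t)\in\Ran P$ is defined by
\[
(g,\phi)_*=-(\mathcal N_1-\mathcal N_2,\phi),\qquad\phi\in\Ran P.
\]
By (H3),
\begin{equation}\label{NN}
|\mathcal N_1-\mathcal N_2|\le C\min\{1,|w_1|+|w_2|\}\,|z| .
\end{equation}
In particular $\|g\|_*\le C\|z\|$. Let $\bar g$ be obtained by averaging $g$ over each time interval $I$ of the partition. We claim that
\begin{equation}\label{gbar}
\int_I\|\bar g\|_*^2dt\le Ch^2\int_I\|z\|^2dt+C\sum_{Q\subset I\times\Omega,\ Q\text{ bad}}|o^1_Q-o^2_Q|^2 .
\end{equation}
To prove this, take $\phi\in\Ran P$ with $\|\phi\|_*=1$. Let $y=b\phi$ and let $\bar y$ be obtained by averaging $y$ over each cube. Then, on $I$,
\[
|I|(\bar g,\phi)_*=-\int_{I\times\Omega}\frac{\mathcal N_1-\mathcal N_2}b(y-\bar y)-\sum_{Q\subset I\times\Omega}\bar y_Q\int_Q\frac{\mathcal N_1-\mathcal N_2}b .
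\]
By \eqref{reg} and Poincar\'e's inequality, $\|y-\bar y\|\le Ch$. So the first term is bounded by $Ch|I|^{1/2}\|z\|_{L^2(I\times\Omega)}$. By \eqref{NN}, a cell which is not bad contributes at most $Ch|Q|^{1/2}|\bar y_Q|\|z\|_{L^2(Q)}$ to the sum. A bad cell contributes at most $|Q|^{1/2}|\bar y_Q||o^1_Q-o^2_Q|$. Since $\sum|Q||\bar y_Q|^2\le C|I|$, the Cauchy--Schwarz inequality gives \eqref{gbar}.

Now define
\[
r(t)=\int_0^t(g-\bar g)\,ds,\qquad
\tilde p(t)=p(t)-r(t)+\sigma\int_{\min\{t,1\}}^1e^{(s-t)\cL}\zeta\,ds .
\]
The function $r$ vanishes at the endpoints of each $I$, and $\int_I\|r\|_*^2\le Ch^2\int_I\|z\|^2$. Moreover,
\[
\tilde p'+\cL\tilde p=\bar g-\cL r,\qquad \tilde p(T)=p(T),\qquad \tilde p(0)\in\cU,\qquad\|\tilde p(0)\|_*\ge e^{-\kappa_1}\sigma\|\zeta\|_* .
\]
The weight $e^{2\Phi}\le1$ varies by a bounded factor on each $I$. Hence \eqref{Z} and \eqref{gbar} give, for small $c_4$,
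\begin{gather}
Z\le C\int_0^Te^{2\Phi}\|\tilde p\|_*^2dt+C\sigma^2\|\zeta\|_*^2,\label{Z2}\\
\int_0^Te^{2\Phi}\|\tilde p'+\cL\tilde p\|_*^2dt\le Ch^2Z+C\sigma^4N.\label{upper}
\end{gather}
We bound the last integral from below. With $v=e^\Phi\tilde p$, it equals
\begin{align*}
\int_0^T\|v'+(\cL-\Phi')v\|_*^2dt&\ge2\int_0^T(v',(\cL-\Phi')v)_*\,dt\\
&=\Big[((\cL-\Phi')v,v)_*\Big]_0^T+\int_0^T\Phi''\|v\|_*^2dt\\
&\ge\frac\lambda2\|\tilde p(0)\|_*^2-\kappa_1\sigma^4\|p(T)\|_*^2+\frac\lambda{2T}\int_0^Te^{2\Phi}\|\tilde p\|_*^2dt .
\end{align*}
Here we used $\Phi'(0)=-\lambda/2$, $\Phi'(T)=0$ and $\tilde p(0)\in\cU$. Both vectors are trapped, so $\|p(T)\|_*^2\le4N$. Since $h^2=c_4^2\lambda/T$, estimate \eqref{Z2} allows us to absorb the term $Ch^2Z$ of \eqref{upper} by fixing $c_4$ small. What remains is $\lambda\sigma^2\|\zeta\|_*^2\le C\sigma^4N$. As $N\le k/\lambda$ and $\lambda^2\ge\sigma$, we conclude that
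\[
\|G\xi_1-G\xi_2\|_*^2\le C\sigma k .
\]

\emph{Step 4. Conclusion.} A ball of radius $\sqrt{C\sigma k}$ in $\R^k$ has Lebesgue measure, and hence standard Gaussian measure, at most $(C'\sigma)^{k/2}$. By \eqref{classes}, the conditional probability that $\xi$ is trapped is at most $(C'^2\sigma)^{k/4}$. This is at most $1/2$ for small $\sigma$, because $k\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let
\[
\varepsilon=\tau^{-\beta},\qquad \beta=\frac1{8(1+n(d+7))},\qquad\lambda=c_2\varepsilon^n,
\]
and let $T,\eta$ be as in Lemma \ref{lescape}. If $\sigma_0$ is small, then $\tau$ is large, and \eqref{window} gives $\lambda\ge\tau^{-1/2}\ge\sqrt\sigma$, $\lambda N\ge1$ and $T\le\tau$. By \eqref{energy},
\begin{equation}\label{totalD}
\int_0^{2\tau}D\,dt\le C .
\end{equation}
Let $\pi(t)$ be the probability that $\cI(\varphi(t))>\varepsilon$. Fix $t$ and put $w(s)=\varphi(t+s)-\varphi(t)$. Lemmas \ref{ldens} and \ref{lescape}, together with the Markov property, give
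\[
\frac{\eta N}2\pi(t)\le\E\Big[\int_0^T\|w\|^2ds+\|w(T)\|_*^2\Big].
\]
By \eqref{garding}, $c_1\|w(s)\|^2\le(\mu(t+s)-\mu(t),w(s))+\kappa_1\|w(s)\|_*^2$. Hence
\[
\|w(s)\|^2\le C\big(\|\nabla\mu(t+s)\|^2+\|\nabla\mu(t)\|^2+\|w(s)\|_*^2\big).
\]
Using \eqref{displ}, we deduce
\[
\eta\,\pi(t)\le CT^2\Big(\int_t^{t+T}D\,ds+D(t)+\sigma^2\Big).
\]
We integrate in $t$ and use \eqref{totalD} and \eqref{window}:
\[
\int_0^\tau\pi\,dt\le\frac{CT^3}\eta\le C\lambda^{-d-7}|\log\sigma|^{(d+9)/2}\le C\varepsilon\,\tau^{3/8}.
\]
Let $\mathcal B$ be the set of $t\in(0,\tau)$ at which $\pi(t)>\varepsilon$ or $D(t)>\varepsilon^2$. Its measure is at most $C\tau^{3/8}+C\tau^{2\beta}\le\sqrt\tau$. Outside $\mathcal B$ we have $\E\,\cI\le(1+\kappa)\varepsilon$, which proves (i). Then (ii) follows from \eqref{curv}. Finally, \eqref{area} and Jensen's inequality give
\[
\E\,\cP\le C/r+C\Gamma(r)\tau^{-\beta/2}.
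\]
To obtain (iii) we take $r=c\log\tau$ with $c$ small. For an algebraic tail we take $r=\tau^c$ and reduce $\beta$.
\end{proof}

\section{Mixtures in the spinodal interval}

\subsection{Decay of the free energy}

A state with few interfaces need not be separated into the pure phases, as the metastable constants show. We now fix a mean concentration $m\in(r_-,r_+)$ and assume that the datum is mixed on large scales. In this case the whole free energy decays, and there are no exceptional times.

\begin{theorem}\label{main2}
There exist $\beta,\sigma_0,C>0$ with the following property. Let $0<\sigma\le\sigma_0$ and let $\tau$ satisfy \eqref{window}. Assume \eqref{data} and
\begin{equation}\label{mixed}
\langle\varphi_0\rangle=m,\qquad\|\varphi_0-m\|_*^2\le\sqrt\tau\,N .
\end{equation}
Then $e(\tau)\le C(\log\tau)^{-\gamma}$. If $J$ has an algebraic tail, then $e(\tau)\le C\tau^{-\beta}$.
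\end{theorem}

The theorem applies to the homogeneous quench $\varphi_0\equiv m$. Since $F(r)\ge c(|r|-1)^2$, it shows that $\varphi(\tau)$ is close to $\pm1$ on most of $\Omega$. By conservation of mass, both phases occupy a positive fraction of the volume.

We need two more deterministic lemmas. The first is a quantitative form of Maxwell's rule. Fix $\delta>0$ such that $[m-\delta,m+\delta]\subset(r_-,r_+)$.

\begin{lemma}\label{lmaxwell}
Let $\nu$ be a probability measure on $\R$ with finite second moment, let $\alpha,\alpha'\in\R$, and put
\begin{align*}
Z={}&\int\Big(|F'(r)-\alpha|^2+\min\{1,|F(r)-\alpha r-\alpha'|^2\}\Big)d\nu\\
&+\nu([m-\delta,m+\delta])+\Big|\int r\,d\nu-m\Big|^2 .
\end{align*}
Then $\int F\,d\nu\le CZ$.
\end{lemma}

\begin{proof}
Since $F'(r)-\kappa_0r$ is bounded, we have $\alpha^2+\int r^2d\nu\le C(1+Z)$. So we may assume that $Z$ is small. Then $\int(r-m)_\pm\,d\nu\ge\delta/3$. By the bound on the second moment, there is a constant $M_1\ge2$ such that both $(m+\delta,M_1]$ and $[-M_1,m-\delta)$ have measure at least $c$. By Chebyshev's inequality, these intervals contain points $u_+$ and $u_-$ with
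\begin{equation}\label{tangent}
|F'(u_\pm)-\alpha|+|F(u_\pm)-\alpha u_\pm-\alpha'|\le C\sqrt Z .
\end{equation}
By (H4), the only line tangent to the graph of $F$ at two distinct points is the horizontal axis. By compactness, $\alpha\to0$ and $u_\pm\to\pm1$ uniformly as $Z\to0$. Near $\pm1$ we have $F\le C|F'|^2$. Hence \eqref{tangent} yields
\[
|\alpha|(u_+-u_-)\le F(u_+)+F(u_-)+C\sqrt Z\le C\alpha^2+C\sqrt Z .
\]
It follows that $|\alpha|\le C\sqrt Z$, and then that $|\alpha'|\le C\sqrt Z$.

Finally, $F\le C|F'|^2$ for $|r|>M_1$, and $F\le C(|F'|^2+\min\{1,F^2\})$ for $|r|\le M_1$. In both ranges $F$ is bounded by $C$ times the first integrand in $Z$, plus $CZ$. We conclude by integrating.
\end{proof}

\begin{lemma}\label{lenergy}
Let $u\in\cV$ satisfy $\langle u\rangle=m$ and $\cD(u)<\infty$. Put $Y=\cI+\cP^\gamma+\cD^{\gamma/2}+\cD$. Then, for all $R\ge1$,
\[
\cE(u)\le C\big(NY+R^2N\cD+R^{-2}\|u-m\|_*^2\big).
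\]
\end{lemma}

\begin{proof}
\emph{Step 1. Interaction energy.} We use the splitting \eqref{split}. Let $v=U$, or $v=\zeta(u)$ for a fixed bounded Lipschitz function $\zeta$. We claim that
\begin{equation}\label{Kv}
(Kv,v)\le CNY .
\end{equation}
In the classical case, Lemma \ref{lsplit} gives $\|\nabla v\|^2\le CN(\cP+\cD)$. In the nonlocal case it gives
\[
\|v(\cdot+x)-v\|^2\le CN\min\{1,|x|(\cP+\sqrt\cD)\}.
\]
By (H1) we then have the stronger estimate
\begin{equation}\label{Jv}
\int_{\R^d}\widetilde J(x)\|v(\cdot+x)-v\|^2dx\le CNY .
\end{equation}

We draw three consequences. First, $KU=f(u)-\kappa_0U$, so
\begin{equation}\label{KU}
\|KU\|^2\le(KU,f(u))\le CNY .
\end{equation}
Second, choose $0\le\zeta\le1$ supported in $(r_-,r_+)$ and equal to $1$ on $[m-\delta,m+\delta]$. The inequality $-q_u(\zeta(u))\le N\cI$ gives
\begin{equation}\label{spin}
|\{|u-m|\le\delta\}|\le CNY .
\end{equation}
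Third, $(KS,S)\le CN\cD$ in the classical case, while $(KS,S)\le C\|S\|^{2-\gamma}\|\nabla S\|^\gamma$ in the nonlocal case. Since $\|S\|^2\le C(N+\cE(u))$, Young's inequality gives $(KS,S)\le\frac12\cE(u)+CNY$. Therefore
\begin{equation}\label{red}
\cE(u)\le2\int_\Omega F(u)\,dx+CNY .
\end{equation}

\emph{Step 2. Balance of pressure.} Define
\[
\Psi(x,y)=\frac{\kappa_0}2x^2-\int_0^xf(y+r)\,dr,\qquad p=\Psi(U,S).
\]
Then
\begin{equation}\label{gradp}
\nabla p=-(KU)\nabla U-(f(u)-f(S))\nabla S .
\end{equation}
For every vector field $X\in H^1(\Omega)^d$ we have
\begin{equation}\label{stress}
\Big|\int_\Omega(KU)\nabla U\cdot X\,dx\Big|\le C\sqrt{NY}\,\|\nabla X\| .
\end{equation}
In the classical case this follows from \eqref{Kv}, the bound $|\nabla U|\le M$ and the identity $\Delta U\nabla U=\dv(\nabla U\otimes\nabla U-\frac12|\nabla U|^2I)$. In the nonlocal case, integration by parts and symmetrization show that the integral equals
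\[
-\frac12\int_\Omega\int_{\R^d}(U(x)-U(y))^2\Big[J(x-y)\dv X(x)+\frac12\nabla J(x-y)\cdot(X(x)-X(y))\Big]dy\,dx .
\]
Since $|U|\le M$, this is bounded by $C\|\nabla X\|\int\widetilde J(x)\|U(\cdot+x)-U\|\,dx$, and \eqref{Jv} applies.

Partition $\Omega$ into equal cubes $Q$ of side comparable to $\min\{R,L\}$, using a single cube if $R\ge L$. A bar will denote averaging over each cube. On a cube, every $L^2$ function of zero mean is the divergence of a field in $H^1_0(Q)^d$ whose gradient is bounded in $L^2$ by a scale invariant constant times the norm of the function \cite[Section III.3]{Ga}. Gluing these fields, we find $X$ with
\[
\dv X=p-\bar p,\qquad R^{-1}\|X\|+\|\nabla X\|\le C\|p-\bar p\| .
\]
We test \eqref{gradp} with $X$, and use \eqref{stress} and Poincar\'e's inequality. This gives
\begin{equation}\label{osc}
\|p-\bar p\|^2+\|S-\bar S\|^2\le CN(Y+R^2\cD).
\end{equation}

\emph{Step 3. Potential energy.} On each cube put $\alpha=\kappa_0\bar S$. Then
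\[
F'(u)-\alpha=\kappa_0(S-\bar S)-KU .
\]
The functions $F(r)-\alpha r$ and $\Psi(r-\bar S,\bar S)$ differ by a constant. Moreover, $|\Psi(u-\bar S,\bar S)-p|\le C|S-\bar S|$ wherever $|S-\bar S|\le1$. Hence, for a suitable constant $\alpha'$ on each cube,
\[
\min\{1,|F(u)-\alpha u-\alpha'|^2\}\le C\big(|p-\bar p|^2+|S-\bar S|^2\big).
\]

If $R<L$, let $\chi_Q\ge0$ be the rescaling to $Q$ of a fixed smooth compactly supported function with mean one on the unit cube. Writing $u-m=\dv\mathbf j$ with $\|\mathbf j\|=\|u-m\|_*$, we get
\[
\sum_Q\frac1{|Q|}\Big|\int_Q\chi_Q(u-m)\,dx\Big|^2\le CR^{-2}\|u-m\|_*^2 .
\]
If $R\ge L$, take $\chi_Q=1$, so that the left-hand side vanishes. We apply Lemma \ref{lmaxwell} to the law of $u$ under $\chi_Q\,dx/|Q|$ and sum over the cubes. By \eqref{KU}, \eqref{spin} and \eqref{osc},
\[
\sum_Q\int_Q\chi_QF(u)\,dx\le C\big(NY+R^2N\cD+R^{-2}\|u-m\|_*^2\big).
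\]
Averaging over all translations of the partition turns the left-hand side into $\int_\Omega F(u)\,dx$. We conclude by \eqref{red}.
\end{proof}

The last argument combines energy, distance and dissipation in the manner of \cite{KO,OW}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mathcal B$ and $\beta$ be given by Theorem \ref{main1}. Put $\omega=(\log\tau)^{-\gamma}$, or $\omega=\tau^{-\beta\gamma/2}$ if $J$ has an algebraic tail. By Jensen's inequality, $\E\,Y(\varphi(t))\le C\omega$ for $t\in(0,\tau)\setminus\mathcal B$. Define
\[
H(t)=\tau^{1/4}+\int_0^t\sqrt D\,ds,\qquad \tilde e(t)=e(t)+C\sigma^2(\tau-t),
\]
with $C$ as in \eqref{energy}. Then $\tilde e$ is nonincreasing, $\tilde e'\le-D$ almost everywhere, and $e(\tau)\le\tilde e\le C$. By \eqref{displ} and \eqref{mixed}, $\E\|\varphi(t)-m\|_*^2\le CNH(t)^2$.

We take expectations in Lemma \ref{lenergy}, with $R^2=\max\{1,H/\sqrt D\}$ (or $R\to\infty$ if $D=0$). Since $\sigma^2\tau\le1/\tau$, this gives
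\[
\tilde e\le C\omega+CH\sqrt D\quad\text{on }(0,\tau)\setminus\mathcal B .
\]
If $e(\tau)\le2C\omega$, we are done. Otherwise,
\begin{equation}\label{EED}
\tilde e\le2CH\sqrt D\quad\text{on }(0,\tau)\setminus\mathcal B .
\end{equation}
On this set, $H'=\sqrt D\le CHD/\tilde e$. On the other hand, $\int_{\mathcal B}\sqrt D\,dt\le C\tau^{1/4}$ by \eqref{totalD}. Since $\int_0^\tau D/\tilde e\,dt\le\log(C/e(\tau))$, Gronwall's lemma yields
\[
H(\tau)\le C\tau^{1/4}e(\tau)^{-C_1}
\]
for some constant $C_1$. Using \eqref{EED} once more, we find
\[
C\ge\int_{(0,\tau)\setminus\mathcal B}D\,dt\ge\frac{c\,\tau\,e(\tau)^2}{H(\tau)^2}\ge c\sqrt\tau\,e(\tau)^{2+2C_1}.
\]
In either case $e(\tau)\le C\omega+C\tau^{-1/(4+4C_1)}$, which proves the theorem.
\end{proof}

\subsection{Stable equilibria}

The same lemmas show that the deterministic equation \eqref{ch} has no stable fine pattern. In the setting of \cite{GG}, but with periodic boundary conditions, this restricts the equilibria that can attract a neighborhood.

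\begin{corollary}
Let $u$ be an equilibrium of \eqref{ch} with $\langle u\rangle=m$ and $\cL_u\ge0$. Then $\cE(u)\le CN(\log L)^{-\gamma}$. If $J$ has an algebraic tail, then $\cE(u)\le CNL^{-\beta}$.
\end{corollary}

\begin{proof}
Here $\cD=0$, and Lemma \ref{ldens} gives $\cI\le CN^{-1/n}$. For large $L$ we use \eqref{area} with $r=c\log L$ or $r=L^c$; for bounded $L$ we take $r=1$. Then we let $R\to\infty$ in Lemma \ref{lenergy}.
\end{proof}

\section{Optimality of the estimates}

The logarithm in Theorems \ref{main1} and \ref{main2} cannot be improved in general.

\begin{proposition}
Let $d=1$, $K=-\Delta$, $m=0$, and let $F$ be even. For every large $\tau$ there are $L\in[\tau,2\tau]$ and a datum satisfying \eqref{data} and \eqref{mixed} such that, for all $0<\sigma\le\tau^{-3}$ and all $t\in(0,\tau]$,
\[
\min\{e(t),\E\,\cP(\varphi(t))\}\ge c/\log\tau .
\]
\end{proposition}

\begin{proof}
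Let $u$ be the odd periodic solution of $u''=F'(u)$ with amplitude close to $1$ whose consecutive zeros are at distance $l=C_2\log\tau$. Let $L\in[\tau,2\tau]$ be a multiple of $2l$ and take $\varphi_0=u$. Then $\cE(u)\le CL/l$ and $\|u\|_*^2\le Cl^2L$.

By symmetry, the lowest eigenvalue of $-\partial_x^2+F''(u)$ equals the lowest Neumann eigenvalue between two consecutive extrema of $u$. It is classical that this eigenvalue, which belongs to a single transition layer, is at least $-Ce^{-cl}$ (see \cite{CP}). We choose $C_2$ so that it is at least $-\tau^{-2}$. Combining this bound and \eqref{garding}, with weights $1-1/\tau$ and $1/\tau$, we get
\[
q_u(w)\ge\frac{c_1}{2\tau}\|w\|_{H^1}^2-\frac{\kappa_1}\tau\|w\|_*^2,\qquad w\in\cV\cap\cH .
\]
Let $w=\varphi-u$. In one dimension, $\int|w|^3\le\|w\|_\infty\|w\|^2\le C\|w\|_*\|w\|_{H^1}^2$. Hence
\[
(\mu,w)\ge q_u(w)-C\int_\Omega|w|^3dx\ge-\frac{\kappa_1}\tau\|w\|_*^2
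\]
up to the first time $t_*$ at which $\|w\|_*=c/\tau$. It\^o's formula and Gronwall's lemma give
\[
\E\|w(\min\{\tau,t_*\})\|_*^2\le C\sigma^2L\tau\le C\tau^{-4}.
\]
So $t_*>\tau$ with probability at least $1/2$. On this event we test $w(t)$ with unit bumps centered at the extrema of $u$. We find that $\varphi(t)$ takes values above $1/2$ and below $-1/2$ in every period. Each period therefore carries total variation and energy at least $c$.
\end{proof}

\begin{remark}
For kernels with an algebraic tail, the energy in Theorem \ref{main2} lies between two powers of $\tau$. Indeed, $\widehat K(\theta)\ge c\min\{1,|\theta|^2\}$ and $c\le(r-m)^2+F(r)$. Splitting the frequencies at $|\theta|=s\le1$, we get
\[
c\le\frac{s^2}N\E\|\varphi(\tau)-m\|_*^2+Cs^{-2}e(\tau)\le Cs^2\tau+Cs^{-2}e(\tau).
\]
Thus $c/\tau\le e(\tau)\le C\tau^{-\beta}$.
\end{remark}

\begin{remark}
A waiting time which diverges as $\sigma\to0$ is necessary in Theorem \ref{main2}. If $\varphi_0\equiv m$, then \eqref{garding} and It\^o's formula give $\E\|\varphi(t)-m\|_*^2\le C\sigma^2Ne^{Ct}$. So the solution stays close to $m$ until $t=c|\log\sigma|$. We do not expect the power $2d+18$ in \eqref{window} to be optimal.
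\end{remark}

\begin{remark}
Three problems remain open. For short-range interactions and $d\ge2$, Theorem \ref{main1}(ii) suggests that nearly flat layers are the only obstacle to an algebraic decay of the energy, but we cannot exclude that a quench produces them. The proofs use (H3), so they cover neither the untruncated quartic potential nor the logarithmic one. Finally, Lemma \ref{lescape} needs fresh randomness at each unstable pattern, which random initial data alone do not obviously provide.
\end{remark}

\end{document}
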